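# The local Banach isometric subspace problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a finite-dimensional real, complex or quaternionic normed space, and let $2\le n<\dim X$. We prove that if the $n$-dimensional subspaces in a connected open subset of the Grassmannian are mutually isometric, then on their union the norm is either quadratic or cylindrical. This local form of Banach's problem was known only over $\mathbb R$, for $n=2,3$. We also show that positive measure suffices: every non-Euclidean isometry class is, up to a null set, an open set of subspaces along which the unit ball is a cylinder. No smoothness is assumed.

## 1. Introduction

Throughout, $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$ and spaces are finite-dimensional right $\mathbb F$-vector spaces. Subspaces, dimensions and linear maps, including isometries, are taken over $\mathbb F$ unless stated otherwise.

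A *norm* is a convex, positively homogeneous function $\Phi$ that is positive away from $0$. For $\mathbb F\ne\mathbb R$ we also require $\Phi(x\theta)=\Phi(x)$ when $|\theta|=1$. Over $\mathbb R$ we do not require symmetry. A norm is *Euclidean* if it comes from an inner product. We write $|\cdot|$ for an auxiliary Euclidean norm.

### Previous results

Banach [3] asked whether a normed space whose $n$-dimensional subspaces are all isometric must be Euclidean. This is now a theorem.

**Global theorem.** *If $2\le n<\dim X$ and all $n$-dimensional subspaces of $X$ are isometric, then $X$ is Euclidean.*

Gromov [8] proved it for even $n$ over $\mathbb R$ and $\mathbb C$. Other cases are in [2, 4, 5, 10]. Lu and Yang [12] completed the real case. Acuaviva and Kania [1] completed the complex case and proved the quaternionic one; see also [7]. Non-symmetric real norms reduce to symmetric ones by Montejano's theorem [13], as explained in [10, §1].

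The proofs in [1, 8, 12] use the topology of the whole Grassmannian. They give no information when only some of the subspaces are isometric. The *local problem* asks what follows if the subspaces in an open set are isometric. Ivanov [9] solved it for planes in smooth, strictly convex real three-dimensional spaces. Ivanov, Mamaev and Nordskova [11], building on [10], solved it over $\mathbb R$ for $n=2$ and $n=3$. To our knowledge no other case was known.

### New results

Let $(X,\Phi)$ be a normed space over $\mathbb F$, and let $2\le n<\dim X$.

**Theorem A.** *Let $U\subset \mathrm{Gr}_n(X)$ be a nonempty connected open set of mutually isometric subspaces. Then one of the following holds.*

1. *There is a positive semidefinite Hermitian form $h$ on $X$ with $\Phi(x)^2=h(x,x)$ for all $x\in\bigcup_{H\in U}H$.*
2. *There are a subspace $Y$ complementary to every $H\in U$ and a norm on $X/Y$ with $\Phi(x)=\|x+Y\|$ for all $x\in\bigcup_{H\in U}H$.*

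Conversely, either alternative implies that the members of $U$ are isometric.

Call $H\in\mathrm{Gr}_n(X)$ *cylindrical* if it has a complement $Y$ such that, for some $\kappa>0$,
$$\Phi(x+y)=\Phi(x)\qquad(x\in H,\ y\in Y,\ |y|\le\kappa|x|).$$
All subspaces near a cylindrical $H$ are cylindrical, with the same $Y$, and are isometric to $H$.

**Theorem B.** *Let $E$ be a non-Euclidean $n$-dimensional normed space. Then almost every $H\in\mathrm{Gr}_n(X)$ that is isometric to $E$ is cylindrical.*

Theorem A is new for $n\ge4$ over $\mathbb R$, and for all $n$ over $\mathbb C$ and $\mathbb H$. Theorem B appears to be new in every dimension.

**Corollary C.**

1. *If $X$ is strictly convex, every non-Euclidean isometry class in $\mathrm{Gr}_n(X)$ has measure zero.*
2. *Let $K\subset\mathbb R^N$ be a convex body with $C^1$ boundary and $0$ in its interior, and let $2\le n<N$. If its orthogonal projections onto a positive-measure set of $n$-dimensional subspaces are linearly equivalent, then these projections are centred ellipsoids.*
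3. *Let $M^n$, $n\ge2$, be a $C^2$ hypersurface in a strictly convex real normed space, and suppose all its tangent spaces are isometric. If its second fundamental form is nondegenerate at one point, the induced Finsler metric is Riemannian.*

Part 3 extends Ivanov's theorem on monochromatic surfaces [9] to all dimensions. All these results follow from one statement about hyperplanes.

**Theorem D.** *Let $\dim X=n+1\ge3$. If a hyperplane $H$ is a Lebesgue density point of its isometry class in $\mathrm{Gr}_n(X)$, then $H$ is Euclidean or cylindrical.*

### Method

The isometries between nearby hyperplanes satisfy a first-order equation. It expresses the tangency condition found in [9, 10]. Those papers classify the tensors satisfying this condition, and that step restricts them to $n\le3$. We avoid the classification.

We show instead that the equation is of finite type (§2). Near a density point the isometries then agree with a real-analytic family, although the norm itself may be nonsmooth (§3). We continue this family analytically, far beyond the region where it describes $\Phi$. It can break down only by losing rank (§4), and a loss of rank, however far away, produces a segment on the original unit sphere. In suitable coordinates convexity excludes this. The continued family then defines either a cylinder or a new norm all of whose hyperplanes are isometric (§5). The global theorem is used once, for that new norm.

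## 2. Coherent families

Fix an $n$-dimensional normed space $(H,\varphi)$, $n\ge2$. Regard $P=\mathrm{Hom}_{\mathbb F}(H,\mathbb F)$ as a real Euclidean space, with $|a|=\max_{|x|=1}|a(x)|$. Let $B$ be its closed unit ball and $B_r$ its open ball of radius $r$. Put $x^\perp=\{a\in P:a(x)=0\}$. If $x,x'$ are independent, then $a\mapsto(a(x),a(x'))$ maps onto $\mathbb F^2$, so $P=x^\perp+x'^\perp$.

A family $(p_a)$ of functions on $H$, indexed by a subset of $P$, is *coherent* if
$$p_a(x)=p_b(x)\quad\text{whenever }a(x)=b(x).$$
For example, a norm $\Phi$ on $H\oplus\mathbb F$ gives the coherent family $\Phi_a(x)=\Phi(x,a(x))$ of its restrictions to graphs.

Let $G$ be the compact isometry group of $\varphi$, with Lie algebra $\mathfrak g$. The set
$$\mathcal M=\{\varphi\circ g:g\in GL(H)\}\cong G\backslash GL(H)$$
is a real-analytic manifold. If the functions $\varphi\circ g_j$ are bounded at each point of a spanning set, then the maps $g_j$ are bounded. Consequently the topology of $\mathcal M$ is that of locally uniform convergence, and isometry classes in Grassmannians are closed.

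A *solution* on a convex open set $D\subset P$ is a real-analytic coherent map $p:D\to\mathcal M$.

Choose a real complement $T$ of $\mathfrak g$ in $\mathrm{End}(H)$, and let $m=\dim_{\mathbb R}T$. The map $v\mapsto\varphi_v:=\varphi\circ(I+v)$, for small $v\in T$, parametrises a neighbourhood of $\varphi$ in $\mathcal M$.

Let $\Sigma$ be the cone of differentiability points of $\varphi$. We use three standard facts [14, §§24–25]:

- $\Sigma$ has full measure;
- subgradients at $y$ tend to $d\varphi_x$ as $y\to x\in\Sigma$;
- each subdifferential $\partial\varphi(y)$ is the convex hull of the limits of $d\varphi_x$ as $x\to y$ in $\Sigma$.

For $x\in\Sigma$ and $v\in\mathrm{End}(H)$ put $\ell_x(v)=d\varphi_x(vx)$. The second fact gives
$$\varphi_v(x)-\varphi_{v'}(x)=\ell_x(v-v')+o(|v-v'|)\qquad(v,v'\to0).\tag{1}$$

**Lemma 2.1.** *As $x$ ranges over any full-measure subset of $\Sigma$, the functionals $\ell_x|_T$ span $T^*$.*

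*Proof.* Suppose $v\in T$ and $\ell_x(v)=0$ almost everywhere. By Fubini's theorem, for almost every $x$ the locally Lipschitz function $t\mapsto\varphi(e^{tv}x)$ has derivative zero almost everywhere. Hence $e^{tv}\in G$, and $v\in\mathfrak g\cap T=0$. ∎

### The equation

Define the real vector space
$$\mathcal Z=\{R\in\mathrm{Hom}_{\mathbb R}(P,\mathrm{End}\,H):\ \ell_x(R_h)=0\text{ for all }x\in\Sigma,\ h\in x^\perp\}.$$
By the third fact, each $R\in\mathcal Z$ satisfies $\xi(R_hy)=0$ for all $y\ne0$, $h\in y^\perp$ and $\xi\in\partial\varphi(y)$.

Let $\Pi$ be a linear projection with kernel $\mathcal Z$. For a smooth map $g:D\to GL(H)$ put
$$\mathcal E[g](a)=\Pi R(a),\qquad R(a)_h=(\partial_{h\circ g(a)}g)(a)\,g(a)^{-1}.$$

Let $a,b\in D$ and $h=b-a\in x^\perp$. Write $a_t=a+th$ and $g_t=g(a_t)$. Wherever the Lipschitz function $t\mapsto\varphi(g_tx)$ is differentiable, its derivative equals $\xi_t(\dot g_tx)$ for every $\xi_t\in\partial\varphi(g_tx)$. Moreover $\dot g_tx=R(a_t)_{hg_t^{-1}}\,g_tx$ and $hg_t^{-1}\in(g_tx)^\perp$. Therefore
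$$\varphi(g(b)x)-\varphi(g(a)x)=\int_0^1\xi_t\big(\mathcal E[g](a_t)_{hg_t^{-1}}\,g_tx\big)\,dt.\tag{2}$$

**Lemma 2.2.** *On a convex open set $D$, the family $\varphi\circ g(a)$ is coherent if and only if $\mathcal E[g]=0$. An analytic map $D\to\mathcal M$ that is coherent near one point is a solution.*

*Proof.* If $\mathcal E[g]=0$, use (2). Conversely, let $y\in\Sigma$ and $h\in y^\perp$, and put $x=g(a)^{-1}y$. Differentiating $\varphi(g(\cdot)x)$ at $a$ in the direction $hg(a)\in x^\perp$ gives $\ell_y(R(a)_h)=0$.

An analytic map to $\mathcal M$ lifts locally to analytic maps $g$, and the equation $\mathcal E[g]=0$ persists under analytic continuation. So a map that is coherent near one point is locally coherent. It is then coherent, because the slices $D\cap(a+x^\perp)$ are connected. ∎

For small $T$-valued $Q$ write $\mathcal E(Q)=\mathcal E[I+Q]$. Then
$$\mathcal E(Q)=LQ+N(Q),\qquad LQ=\Pi\,DQ,\qquad N(Q)=A(Q)\,DQ,$$
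where $A$ is analytic near $0$ and $A(0)=0$. Also $\mathcal E(Q(r\,\cdot))=r\,\mathcal E(Q)(r\,\cdot)$.

**Lemma 2.3 (finite type).** *There is a homogeneous constant-coefficient differential operator $\mathcal D$ of order $m-1$ such that $D^mv=\mathcal DLv$ for every $T$-valued distribution $v$.*

*Proof.* Let $v$ be a polynomial with $Lv=0$. Then $\partial_h\ell_x(v)=0$ for $x\in\Sigma$ and $h\in x^\perp$. Fix $x\in\Sigma$. By Lemma 2.1,
$$\ell_x=\sum_{i=1}^mc_i\ell_{x_i}\ \text{ on }T,\quad\text{for some }x_i\in\Sigma\setminus x\mathbb F,\ c_i\in\mathbb R.\tag{3}$$
Given $h_1,\dots,h_m\in P$, choose $h_i'\in x_i^\perp$ with $h_i-h_i'\in x^\perp$. Then
$$\partial_{h_1}\cdots\partial_{h_m}\ell_x(v)=\partial_{h_1'}\cdots\partial_{h_m'}\ell_x(v)=\sum_ic_i\,\partial_{h_1'}\cdots\partial_{h_m'}\ell_{x_i}(v)=0.$$
By Lemma 2.1 again, $\deg v<m$. So $L$ is injective on homogeneous polynomials of degree $m$. This says that the linear map expressing $D^{m-1}Lv$ in terms of $D^mv$ is injective. A left inverse of it gives $\mathcal D$. ∎

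Fix orthonormal real coordinates on $P$. For a formal power series $f=\sum f_\alpha a^\alpha$ put
$$\|f\|_0=\sum|f_\alpha|,\qquad\|f\|_1=\sum|\alpha||f_\alpha|.$$
Let $Jf$ be its part of degree less than $m$.

**Lemma 2.4 (convergence).** *The following holds for every sufficiently small $\varepsilon_0>0$. If $Q$ is a formal power series with $Q(0)=0$, $\mathcal E(Q)=0$ and $\|JQ\|_1\le\varepsilon_0$, then $\|Q\|_1\le2\varepsilon_0$. In particular, $Q$ converges on $B$.*

*Proof.* For $f$ homogeneous of degree $d-1$, put $Sf=0$ if $d<m$, and otherwise
$$Sf(a)=\frac{(d-m)!}{d!}\,(\mathcal Df)(a)[a,\dots,a].$$
Euler's identity and Lemma 2.3 give $SL=I-J$. Since $\|\mathcal Df\|_0\le Cd^{m-1}\|f\|_0$, we have $\|Sf\|_1\le C\|f\|_0$, with a constant independent of $d$. The Banach algebra property of $\|\cdot\|_0$ gives, for small series without constant term,
$$\|N(Q')-N(Q'')\|_0\le C(\|Q'\|_1+\|Q''\|_1)\,\|Q'-Q''\|_1.$$
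Hence $Q'\mapsto JQ-SN(Q')$ is a contraction of the ball $\|Q'\|_1\le2\varepsilon_0$ and has a fixed point there.

The series $Q$ is a formal fixed point of the same map. Formal fixed points are unique, because the degree-$d$ part of $SN(Q')$ involves only parts of $Q'$ of degree less than $d$. ∎

## 3. From a density point to an analytic solution

We need a compactness lemma that tolerates missing parameters.

**Lemma 3.1.** *Let $k\ge m$. Let $\Lambda_j\subset B$ be compact, with $\mathrm{vol}(B\setminus\Lambda_j)\to0$. Let $u_j:\Lambda_j\to T$ be continuous and $Q_j:B\to T$ smooth, both tending uniformly to $0$. Suppose that each family $(\varphi_{u_j(a)})_{a\in\Lambda_j}$ is coherent. Suppose also that, for some numbers $M_j>0$,*
$$|u_j-Q_j|\le M_j\ \text{ on }\Lambda_j,\qquad \mathcal E(Q_j)/M_j\to f\ \text{ uniformly on }B,$$
*where $f$ is a polynomial of degree less than $k$. Put $v_j=(u_j-Q_j)/M_j$. Then there is a polynomial $v$ of degree at most $k$, with $Lv=-f$, such that $\sup_{\Lambda_j}|v_j-v|\to0$ along a subsequence.*

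*Proof.* **Weak convergence.** Fix $x\in\Sigma$. Coherence, (1) and (2) give
$$\ell_x\big(v_j(a+h)-v_j(a)\big)+\int_0^1\ell_x\big(f(a+th)_h\big)\,dt\longrightarrow0,\tag{4}$$
uniformly over $a,\,a+h\in\Lambda_j$ with $h\in x^\perp$.

Extend $v_j$ by zero and pass to a weak-* limit $v$ in $L^\infty(B)$. Take the limit in (4) for fixed $h$, and then differentiate in $h$ at $0$. We obtain $\ell_x(\partial_hv+f_h)=0$ as distributions on $B_1$, for all $x\in\Sigma$ and $h\in x^\perp$. Thus $Dv+f$ takes values in $\mathcal Z$. Since $\Pi f=f$, this means $Lv=-f$. By Lemma 2.3, $v$ is a polynomial of degree at most $k$.

Put $w_j=(v_j-v)\mathbf 1_{\Lambda_j}$. These functions are uniformly bounded and tend to $0$ weak-*. The left side of (4) vanishes with $v$ in place of $v_j$. So, for each $x\in\Sigma$,
$$\sup\big\{|\ell_x(w_j(a)-w_j(b))|:\ a,b\in\Lambda_j,\ a(x)=b(x)\big\}\to0.\tag{5}$$

**Convergence in $L^2$.** For $s\in\mathbb F$, let $\psi_j^x(s)$ be the maximum of $\ell_x(w_j)$ on $\{a\in\Lambda_j:a(x)=s\}$, or $0$ if that set is empty. These are uniformly bounded Borel functions. By (5),
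$$\ell_x(w_j(a))-\psi_j^x(a(x))\to0\quad\text{in }L^2(B).$$
The image of Lebesgue measure on $B$ under $a\mapsto a(x)$ has an almost everywhere positive density on $\{|s|\le|x|\}$. Hence $\psi_j^x\to0$ weak-* in $L^\infty(\mathbb F)$.

Let $x,x'\in\Sigma$ be independent. Then $\psi_j^x\otimes\psi_j^{x'}\to0$ weak-* in $L^\infty(\mathbb F^2)$, because tensor products span a dense subspace of $L^1(\mathbb F^2)$. The image measure under $a\mapsto(a(x),a(x'))$ is absolutely continuous. It follows that
$$\int_B\ell_x(w_j)\,\ell_{x'}(w_j)\to0.$$
Now (3) gives $\int_B\ell_x(w_j)^2\to0$. By Lemma 2.1, $w_j\to0$ in $L^2(B)$.

**Uniform convergence.** Choose $\eta_j\to0$ so that the sets
$$\Gamma_j=(B\setminus\Lambda_j)\cup\{|w_j|>\eta_j\}$$
have volume tending to $0$. Let $a_j\in\Lambda_j$ maximise $|w_j|$. We may assume $a_j\to a_\infty$.

Put $\delta=\dim_{\mathbb R}\mathbb F<\dim_{\mathbb R}P$. Unitary invariance and polar coordinates give
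$$\int_{|x|=1}\mathrm{vol}_{\delta(n-1)}\big(\Gamma_j\cap(a_j+x^\perp)\big)\,dx=c\int_{\Gamma_j}|b-a_j|^{-\delta}\,db\longrightarrow0.$$
Along a subsequence, the integrand on the left tends to $0$ for almost every $x$. For almost every unit $x$ we also have $|a_\infty(x)|<1$, so the volumes of the slices $B\cap(a_j+x^\perp)$ have a positive limit.

For such $x\in\Sigma$ and large $j$, the slice therefore contains a point outside $\Gamma_j$. By (5), $\ell_x(w_j(a_j))\to0$. Lemma 2.1 gives $w_j(a_j)\to0$. ∎

**Proposition 3.2.** *Let $\Phi$ be a norm on $H\oplus\mathbb F$ with $\Phi_0=\varphi$. Suppose $0$ is a density point of the closed set $\Lambda=\{a:\Phi_a\in\mathcal M\}$. Then there is a solution $p$ on some ball $B_\varepsilon$ with $p_a=\Phi_a$ for all $a\in\Lambda\cap B_\varepsilon$.*

*Proof.* For small $a\in\Lambda$ write $\Phi_a=\varphi_{u(a)}$, where $u$ is continuous and $u(0)=0$. We have $\Phi_a(x)-\varphi(x)=O(|a|)$. Applying (1) at $m$ points $x$ for which the $\ell_x$ form a basis of $T^*$, we get $u(a)=O(|a|)$.

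The sets $\Lambda_r=B\cap r^{-1}\Lambda$ become dense in $B$ as $r\to0$. Hence:

(P) On polynomials of degree at most $k$, the supremum norm over $\Lambda_r$ is equivalent to the coefficient norm, uniformly for small $r$.

In particular, a polynomial that is $O(|a|^s)$ on $\Lambda$ has no terms of degree less than $s$.

**Step 1: $u$ has a Taylor expansion to every order.** Suppose that $s\ge1$ and that $u-Q=O(|a|^s)$ on $\Lambda$ for some polynomial $Q$. This holds for $s=1$. Fix an integer $k\ge\max(m,s,\deg Q)$. Put
$$e(r)=\min_{\deg\pi\le k}\ \sup_{a\in\Lambda_r}|u(ra)-Q(ra)-\pi(a)|,$$
and let $\pi_r$ be a minimiser. By (P), the coefficients of $\pi_r$ are $O(r^s)$.

Set $Q_r=Q(r\,\cdot)+\pi_r$. Both $Q_r$ and $Q(r\,\cdot)$ are $O(r)$ in $C^1(B)$. So, uniformly on $B$,
$$\mathcal E(Q_r)=r\,\mathcal E(Q)(r\,\cdot)+L\pi_r+O(r^{s+1})=f_r+O(r^{s+1}),$$
where $f_r$ is a polynomial of degree less than $k$. The last equality is Taylor's formula for $\mathcal E(Q)$.

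We claim that $e(r)=O(r^{s+1})$. Otherwise choose $r_j\to0$ with $e(r_j)/r_j^{s+1}\to\infty$, and put $M_j=\max(e(r_j),\|f_{r_j}\|_0)$. We may assume $f_{r_j}/M_j\to f$. Apply Lemma 3.1 to $u(r_j\,\cdot)$ and $Q_{r_j}$, and let $v$ be the resulting polynomial. Since $\pi_{r_j}+M_jv$ is a competitor in the definition of $e(r_j)$, we get $e(r_j)=o(M_j)$. This forces $v=0$, and hence $f=-Lv=0$. Thus $M_j=o(M_j)$, a contradiction.

We finish this step with Campanato's dyadic argument [6]. Let $\sigma\in(s,s+1]$ be a non-integer. The polynomial $Q_r(\cdot/r)$ approximates $u$ on $\Lambda\cap rB$ to within $O(r^\sigma)$. By (P), its degree-$d$ coefficients change by $O(r^{\sigma-d})$ when $r$ is halved. Sum these changes along $r=2^{-i}$. For $d<\sigma$ the coefficients converge, with error $O(r^{\sigma-d})$. For $d>\sigma$ they are $O(r^{\sigma-d})$. The limiting terms of degree less than $\sigma$ therefore form a polynomial $Q'$ with $u-Q'=O(|a|^\sigma)$ on $\Lambda$.

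We thus reach $s=3/2,\,5/2,\dots$ in turn. By (P), the approximating polynomials determine a single formal series $\widehat Q$, with $\widehat Q(0)=0$, whose truncations satisfy
$$u-\widehat Q_{\le d}=O(|a|^{d+1})\quad\text{on }\Lambda.$$

**Step 2: $\widehat Q$ converges to a solution.** Suppose $\mathcal E(\widehat Q)\ne0$. Let $f$ be its lowest nonzero homogeneous part, of degree $d$. Apply Lemma 3.1 to $u(r\,\cdot)$ and $\widehat Q_{\le d+1}(r\,\cdot)$, with $M=r^{d+1}$ and $r\to0$. The normalised differences tend to $0$, so $f=0$, a contradiction.

Thus $\mathcal E(\widehat Q)=0$. Lemma 2.4, applied to $\widehat Q(r\,\cdot)$ for small $r$, shows that $\widehat Q$ converges near $0$. By Lemma 2.2, $p_a=\varphi_{\widehat Q(a)}$ is a solution.

**Step 3: $u=\widehat Q$ on $\Lambda$ near $0$.** The function $M(r)=\sup_{\Lambda\cap rB}|u-\widehat Q|$ decays faster than every power of $r$. Suppose it is always positive. Then $M(r_j/2)/M(r_j)\to0$ for some sequence $r_j\to0$. Lemma 3.1, with $M_j=M(r_j)$ and $f=0$, gives a polynomial $v$ with $\sup_B|v|=1$ that vanishes on $B_{1/2}$. This is impossible. ∎

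## 4. Continuation of solutions

**Lemma 4.1.** *Let $p$ be a solution on $D$ and let $b\in\partial D$. If $p_a$ converges in $\mathcal M$ as $a\to b$ in $D$, then $p$ extends analytically to a neighbourhood of $b$.*

*Proof.* The results of §2 apply with any element of $\mathcal M$ as base point, so we may assume that the limit is $\varphi$. Choose $a_j\to b$ in $D$ and $\gamma_j\to I$ in $GL(H)$ with $p_{a_j}\circ\gamma_j=\varphi$. For $r_j\in(0,1]$ define an analytic germ $Q_j$ by
$$\varphi_{Q_j(h)}=p_{a_j+r_jh\gamma_j^{-1}}\circ\gamma_j.\tag{6}$$
The right side is coherent in $h$. Hence $Q_j(0)=0$ and $\mathcal E(Q_j)=0$.

Take $r_j\in(0,1]$ as large as possible subject to $\|JQ_j\|_1\le\varepsilon_0$. By Lemma 2.4, $\|Q_j\|_1\le2\varepsilon_0$. By convexity and the identity theorem, (6) holds for all $h\in B_1$ for which its right side is defined.

If $r_j\not\to0$, then $b\in a_j+r_jB_1\gamma_j^{-1}$ for some $j$, and (6) gives the extension.

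Suppose $r_j\to0$. Then $\|JQ_j\|_1=\varepsilon_0$ for large $j$. A subsequence of $Q_j$ converges coefficientwise, and locally uniformly on $B_1$, to an analytic map $Q$ with $JQ\neq0$. Let $h$ belong to the nonempty open set $B_1\cap(D-b)$. For large $j$ we have $a_j+h\gamma_j^{-1}\in D$, and hence $a_j+r_jh\gamma_j^{-1}\in D$. The latter points tend to $b$, so (6) gives $Q(h)=0$. Thus $Q\equiv0$, a contradiction. ∎

Call a nonempty convex open set $D\subset P$ *admissible* if $\theta D=D$ for all $\theta\in\mathbb F$ with $|\theta|=1$, and each boundary point has exactly one supporting real hyperplane.

Every real functional on $P$ has the form $a\mapsto\mathrm{Re}\,a(x)$. So each $b\in\partial D$ has a unique *normal*: the unit vector $x\in H$ such that $\mathrm{Re}\,a(x)<\mathrm{Re}\,b(x)$ for all $a\in D$. Invariance under unit scalars gives
$$b(x)=\sup_{a\in D}|a(x)|>0.\tag{7}$$

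**Lemma 4.2.** *Let $p$ be a solution on an admissible set $D$, and let $b\in\partial D$ have normal $x$.*

1. *As $a\to b$ in $D$, the functions $p_a$ converge locally uniformly to a function $p_b=\varphi\circ g$, where $g\in\mathrm{End}(H)$ and $\ker g\subset x\mathbb F$.*
2. *If $c\in D$ and $c(z)=b(z)$, then $p_b(z)=p_c(z)$.*
3. *If $b'\in\partial D$ also has normal $x$, then $p_{b'}(x)=p_b(x)$.*

*Proof.* If $c\in D$ and $c(z)=b(z)$, coherence gives, as $a\to b$,
$$p_a(z)=p_{c+a-b}(z)\longrightarrow p_c(z).$$
Such a $c$ exists for every $z\notin x\mathbb F$. Otherwise $b+z^\perp$ would miss $D$, and so would lie in the unique supporting hyperplane at $b$. Then $\mathrm{Re}\,h(x)=0$ for all $h\in z^\perp$, which forces $z\in x\mathbb F$.

Write $p_a=\varphi\circ g_a$. We have shown that $p_a(z)$ has a positive limit for each $z\notin x\mathbb F$. Hence $g_a$ stays bounded. All its limit points $g$ give the same function $\varphi\circ g$, and they satisfy $\ker g\subset x\mathbb F$. This proves 1 and 2.

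For 3, note that $b(x)=b'(x)$ by (7). So $p_{\tau b}(x)=p_{\tau b'}(x)$ for $0<\tau<1$, and we let $\tau\to1$. ∎

Call $b$ *singular* if $p_b\notin\mathcal M$. This happens exactly when $p_b(x)=0$, and then $p_b$ is invariant under translation by $x\mathbb F$. By part 3, boundary points with the same normal are either all singular or all nonsingular.

A solution germ at $0$ has at most one extension to a given convex open neighbourhood of $0$. Extensions to two such neighbourhoods agree on their intersection. We denote all of them by $p$.

**Lemma 4.3.** *Let $D$ be bounded and admissible. Let $t$ be the supremum of the numbers $\tau$ for which a given solution germ extends to $\tau D$. If $t<\infty$, the germ extends to $tD$ and has a singular point on $\partial(tD)$.*

*Proof.* The extensions for $\tau<t$ give one on $tD$. Suppose there is no singular point. By Lemmas 4.1 and 4.2, $p$ extends to a ball about each boundary point. If two of these balls meet, their intersection meets $tD$, by convexity. So the extensions agree on overlaps. By compactness they give an analytic extension to $t'D$ for some $t'>t$. It is a solution by Lemma 2.2, a contradiction. ∎

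## 5. Proof of Theorem D

We use the following elementary fact several times.

(C) If a convex function $f$ equals $f(0)$ on a set $\Gamma$ with $0\in\operatorname{int}\operatorname{conv}\Gamma$, then $f=f(0)$ on $\operatorname{conv}\Gamma$.

Indeed, $f$ attains its maximum over $\operatorname{conv}\Gamma$ at an interior point.

Call $y\in X$ *flat at* $z$ if $\Phi(z+yt)=\Phi(z)$ for all small $t\in\mathbb F$. By (C), the flat vectors form a subspace $\mathrm{Fl}(z)$. If $z$ is an extreme point of the unit ball of a subspace $H$, then $\mathrm{Fl}(z)\cap H=0$.

### Step 0: coordinates

Let $H$ be as in Theorem D and put $\varphi=\Phi|_H$. Fix an extreme point $z$ of the unit ball of $H$, and scale $|\cdot|$ so that $|z|=1$. The space $\mathrm{Fl}(z)$ has dimension at most one and meets $H$ trivially. So we can choose $e\notin H$ with
$$\mathrm{Fl}(z)\subset e\mathbb F.$$
Write $(x,s)=x+es$. The graphs of the functionals $a\in P$ form a chart of the Grassmannian at $H$. Proposition 3.2 therefore applies; let $\Lambda$, $\varepsilon$ and $p$ be as there.

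For a unit vector $x\in H$, a real number $s>0$ and $w\in H$, consider the identity
$$\Phi\big(w+(x,s)\,(s-c(x))^{-1}c(w)\big)=\varphi(w)\qquad\big(c\in\Lambda,\ |c|<\kappa\big),\tag{8}$$
where $0<\kappa\le\min(\varepsilon,s)$. We make two observations about it.

**(a)** *Suppose $p$ extends to an admissible set $D\supset B_\kappa$, where $\kappa\le\varepsilon$. Let $b\in\partial D$ be singular, with normal $x$, and put $s=b(x)$. Then (8) holds for every $w\in\ker b$.*

By (7), $s\ge\kappa$. Put $t=(s-c(x))^{-1}c(w)$. Then $c(w+xt)=st=b(w+xt)$. Using Lemma 4.2(2) twice, we get
$$\Phi(w+xt,st)=p_c(w+xt)=p_b(w+xt)=p_b(w)=p_0(w)=\varphi(w).$$

**(b)** *Identity (8) never holds with $w=z$.*

Suppose it does. The map $t(c)=(s-c(x))^{-1}c(z)$ is a submersion at $0$, and $t(0)=0$. Since $\Lambda$ has density one at $0$, the set $t(\Lambda\cap B_\kappa)$ lies in no closed real half-space of $\mathbb F$ whose boundary contains $0$. So $0$ is interior to its convex hull. By (C), the vector $(x,s)$ is flat at $z$. This contradicts the choice of $e$, since $x\ne0$.

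### Step 1: from a ball to a strip

*If $p$ extends to $B_\rho$, then it extends to $S_\rho=\{a:|a(z)|<\rho\}$.*

Fix $R>\rho$ and put
$$O_j=\{a:\ R^{-2}|a|^2+j^2|a(z)|^2<1\},\qquad D_j=\operatorname{conv}(B_\rho\cup O_j).$$
A boundary point $b$ of $D_j$ is a convex combination of a point of $\overline{B_\rho}$ and a point of $\overline{O_j}$. Whichever of these has positive weight lies on every supporting hyperplane at $b$. Both ellipsoids are smooth, so this hyperplane is unique. Thus $D_j$ is admissible.

Suppose that $p$ extends to none of the sets $D_j$. Since $D_j\subset B_R$, Lemma 4.3 gives $t_j\in[\rho/R,1)$ and a singular point $b_j\in\partial(t_jD_j)$, with normal $x_j$. By the previous paragraph and Lemma 4.2(3), we may take $b_j$ in $t_j\overline{B_\rho}$ or in $t_j\overline{O_j}$. The first case is impossible, because $p$ is a solution on $B_\rho$. Hence
$$|b_j|\le R,\qquad|b_j(z)|\le1/j.$$

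Each $t_jD_j$ contains $B_\kappa$, where $\kappa=\min(\varepsilon,\rho^2/R)$. So $s_j=b_j(x_j)$ lies in $[\kappa,R]$. The vectors
$$w_j=z-x_js_j^{-1}b_j(z)$$
lie in $\ker b_j$ and tend to $z$. By (a), identity (8) holds for $(x_j,s_j,w_j)$ with this fixed $\kappa$. Passing to the limit along a subsequence gives (8) with $w=z$, contrary to (b).

So $p$ extends to some $D_j$, and $D_j\supset\operatorname{conv}\big(B_\rho\cup(B_R\cap z^\perp)\big)$. As $R\to\infty$, the latter sets exhaust $S_\rho$. The extensions agree on overlaps, which proves the claim.

### Step 2: $p$ extends to all of $P$

Otherwise, by Lemma 4.3, there are a largest ball $B_\rho$ to which $p$ extends and a singular point $b\in\partial B_\rho$. By Step 1, $b\notin S_\rho$, so $|b(z)|=\rho$. Thus $b$ is also a singular boundary point of the admissible set $S_\rho$. Its normal $x$ lies in $z\mathbb F$, and $b(x)=\rho$.

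Let $w\notin z\mathbb F$. Choose $b'\in P$ with $b'(x)=\rho$ and $b'(w)=0$. Then $b'\in\partial S_\rho$ has normal $x$, so it is singular. By (a), identity (8) holds for $(x,\rho,w)$ with $\kappa=\min(\varepsilon,\rho)$. Letting $w\to z$ contradicts (b).

### Step 3: the hyperplanes containing $e$

Put $\Psi(0)=0$, and define $\Psi$ on $X\setminus e\mathbb F$ by
$$\Psi(x,s)=p_a(x)\quad\text{for any }a\in P\text{ with }a(x)=s.$$
By coherence, $\Psi$ is well defined. It is positive and continuous on $X\setminus e\mathbb F$, since $a$ can be chosen continuously in $(x,s)$. Its restriction to each hyperplane not containing $e$ is a norm isometric to $\varphi$.

Let $W$ be a hyperplane containing $e$. Choose $d\notin W$ and a functional $\mu$ on $X$ with $\mu(e)=1$. The map
$$\iota_j(w)=w+d\,\mu(w)/j$$
takes $W$ isomorphically onto a hyperplane not containing $e$. Hence $\Psi\circ\iota_j=\varphi\circ g_j$ for linear maps $g_j:W\to H$. For $w\in W\setminus e\mathbb F$ we have $\Psi(\iota_jw)\to\Psi(w)>0$. So the $g_j$ are bounded, and every limit point $g_W$ satisfies
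$$\varphi\circ g_W=\Psi\ \text{ on }W\setminus e\mathbb F,\qquad\ker g_W\subset e\mathbb F.$$
By continuity, the function $\varphi\circ g_W$ does not depend on the limit point or on $d$. In particular,
$$\varphi(g_W(et))=\lim_j\Psi\big((e+d/j)t\big)\qquad(t\in\mathbb F).$$
The same $d$ can be used for any two hyperplanes $W$, so this value is independent of $W$. Use it to define $\Psi(et)$. Then $\Psi|_W=\varphi\circ g_W$ for every hyperplane $W\ni e$. There are two cases.

**Case 1: $\Psi(e)>0$.** Every $g_W$ is invertible. So the restriction of $\Psi$ to every hyperplane of $X$ is a norm isometric to $\varphi$. Since $n\ge2$, any two vectors lie in a hyperplane, and hence $\Psi$ is a norm on $X$. By the global theorem $\Psi$ is Euclidean. Therefore so is $\varphi$.

**Case 2: $\Psi(e)=0$.** Every $g_W$ annihilates $e$. Each vector lies in some $W$, so $\Psi(x,s)=\varphi(x)$ for all $(x,s)$. Hence $p_a=\varphi$ for all $a$, and
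$$\Phi(x,c(x))=\varphi(x)\qquad(x\in H,\ c\in\Lambda\cap B_\varepsilon).$$
By density, $\operatorname{conv}(\Lambda\cap B_\varepsilon)$ contains a ball $B_\kappa$. The left side is convex in $c$, so by (C) the identity holds for all $c\in B_\kappa$. Thus $\Phi(x,s)=\varphi(x)$ whenever $|s|<\kappa|x|$, and $H$ is cylindrical.

This proves Theorem D. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Write $X=H_0\oplus e_1\mathbb F\oplus\dots\oplus e_k\mathbb F$ with $\dim H_0=n$. For $A=(a_1,\dots,a_k)\in(H_0^*)^k$ put
$$H_A=\Big\{x+\sum_ie_ia_i(x):x\in H_0\Big\}.$$
Finitely many such charts cover $\mathrm{Gr}_n(X)$. Let $\mathcal C$ be the closed set of those $A$ for which $H_A$ is isometric to $E$.

By the theorems of Fubini and Lebesgue, almost every $A\in\mathcal C$ has the following property: for each $i$, the point $a_i$ is a density point of the slice of $\mathcal C$ obtained by fixing the other coordinates. Varying $a_i$ alone gives a chart of the hyperplanes of $H_A\oplus e_i\mathbb F$. So Theorem D gives vectors $y_i\in e_i+H_A$ and $\kappa>0$ with
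$$\Phi(x+y_it)=\Phi(x)\qquad(x\in H_A,\ |t|\le\kappa|x|).$$
By (C), $\Phi(x+\sum_i y_it_i)=\Phi(x)$ whenever $\sum_i|t_i|\le\kappa|x|$. The vectors $y_i$ span a complement of $H_A$, so $H_A$ is cylindrical. ∎

**Proof of Theorem A.** Suppose first that the members of $U$ are not Euclidean. Every interior point of an isometry class has the slice property used above. So every $H\in U$ is cylindrical.

The complement $Y$ in the definition is unique. Indeed, if $z$ is an extreme point of the unit ball of $H$, then $Y\subset\mathrm{Fl}(z)$ and $\mathrm{Fl}(z)\cap H=0$, so $Y=\mathrm{Fl}(z)$. Subspaces near $H$ have the same $Y$ and induce the same norm on $X/Y$. Since $U$ is connected, alternative 2 holds.

Now suppose that the members of $U$ are Euclidean. The set $\Omega=\bigcup_{H\in U}H\setminus\{0\}$ is open and connected. Let $0\neq x_0\in H\in U$, and choose $d_0\in H$ independent of $x_0$. For $(x,d)$ near $(x_0,d_0)$, the line $x+\mathbb Rd$ lies in a member of $U$. On that line $\Phi^2$ is a polynomial of degree at most two. Hence $\partial_d^3\Phi^2=0$ near $x_0$, as a distribution, for an open set of directions $d$.

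It follows that all third derivatives of $\Phi^2$ vanish on $\Omega$. So $\Phi^2$ agrees on $\Omega$ with a single polynomial $q$ of degree at most two. By homogeneity $q$ is a real quadratic form, and by convexity it is positive semidefinite. For $\mathbb F\ne\mathbb R$ it is invariant under unit scalars. Polarisation now gives alternative 1. ∎

**Proof of Corollary C.** A strictly convex space has no cylindrical subspaces, so part 1 follows from Theorem B.

For part 2, the polar body $K^\circ$ is strictly convex, and its sections are the polars of the projections of $K$. Apply part 1.

For part 3, the Gauss map is a local diffeomorphism near the nondegenerate point. So the common isometry class of the tangent spaces contains an open set. By part 1, that class is Euclidean. ∎

**Remark.** Both alternatives in Theorem A occur. Every space $E$ is cylindrical in $E\oplus_\infty Y$, so the second alternative places no restriction on the sections. Also, strict convexity does not make isometry classes discrete: for a real body of revolution, rotating a generic hyperplane about the axis gives a hypersurface of mutually isometric hyperplanes in the Grassmannian.
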